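\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}\newcommand{\so}{\mathfrak{so}}
\newcommand{\cF}{\mathcal F}\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{thmA}{Theorem A}
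\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\begin{document}

\title{Residual finite-dimensionality of maximal compact subalgebras\\ \vspace{.35cm}
{\large With an appendix on Cartan--Bott periodicity for higher spin}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the maximal compact subalgebra $\fk$ of any symmetrizable Kac--Moody algebra is a subdirect product of finite-dimensional reductive Lie algebras. For an arbitrary generalized Cartan matrix we determine the ideal of $\fk$ that is killed by all finite-dimensional representations; it vanishes unless the diagram contains a cycle of an explicit kind. On the way we prove the Gabber--Kac theorem without assuming symmetrizability. The appendix identifies an infinite tower of irreducible higher spin representations, together with their images, for every simply laced diagram of indefinite type.
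\end{abstract}

\section{Introduction}

The fermions of maximal supergravity carry finite-dimensional representations of the maximal compact subalgebra $\fk$ of the Kac--Moody algebra $E_{10}$, said to be of spin $\frac12$ and $\frac32$ \cite{DKN}, \cite{BHP}. Hainke, K\"ohl and Levy \cite{HKL} generalized the first of these and deduced that, for every symmetrizable Kac--Moody algebra over a formally real field, $\fk$ has a non-trivial finite-dimensional reductive quotient. Kleinschmidt and Nicolai \cite{KN} found representations of spin $\frac52$ and $\frac72$, which were studied further in \cite{LK1}, \cite{KNV}, \cite{LK2}. According to \cite{LK2}, these four are the only elementary representations known in indefinite type. Kleinschmidt, K\"ohl, Lautenbacher and Nicolai \cite{KKLN} constructed an infinite tower in the untwisted affine case and asked whether $\fk$ is \emph{residually finite-dimensional} in general, that is, whether its finite-dimensional representations separate its elements.

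\medskip
In this article we answer that question for every generalized Cartan matrix $A=(a_{ij})$. Draw an arrow $i\to j$ whenever $a_{ij}=-1$ and $a_{ji}$ is odd. Let $A^\flat$ be obtained from $A$ by replacing $a_{ji}$ with $-1$ for each arrow $i\to j$ that lies on an oriented cycle. Our main result (Theorem~\ref{main}) states:
\begin{quote}
\emph{The largest residually finite-dimensional quotient of $\fk(A)$ is $\fk(A^\flat)$, and the elements of $\fk(A^\flat)$ are separated by its finite-dimensional reductive quotients.}
\end{quote}
A symmetrizable matrix satisfies $A^\flat=A$. So every non-zero element of the algebras considered in \cite{HKL} survives in a finite-dimensional reductive quotient. For $E_{10}$ we obtain irreducible representations of dimensions
\[32,\quad 320,\quad 1728,\quad 7040,\quad 24288,\quad\dots,\]
whose direct sum is faithful and whose images are full orthogonal Lie algebras (Theorems~A and~B in the appendix). In particular there are faithful spinorial representations, as asked for in \cite{KNV}.

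\medskip
The key observation is that $\fk$ acts on the twisted module, in the sense of Frenkel, Lepowsky and Meurman \cite{FLM}, of the vertex algebra of the root lattice, and that the graded pieces of this module are finite-dimensional even when the lattice is indefinite. The vertex operators are classical, and Wakimoto \cite{Wa} uses them for root lattices of finite type. The passage to simply laced covers is taken from \cite{HKL}.

\medskip
For non-symmetrizable matrices we need to know that the Lie algebra defined by the Serre relations has no non-zero graded ideal meeting the Cartan subalgebra trivially. Gabber and Kac \cite{GK} proved this in the symmetrizable case, and to our knowledge the general case has remained open. We prove it in Theorem~\ref{GK}. The Casimir operator is replaced by a K\"ahler identity of the kind used by Teleman \cite{Te} and Slofstra \cite{Sl} for affine and symmetrizable algebras, and the necessary positivity comes from an infinite cover. Readers interested only in symmetrizable matrices can skip Sections~\ref{secGK} and~\ref{secquot} (see Remark~\ref{shortcut}).

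\medskip
One feature of \cite{HKL} does not carry over: the separating quotients that we construct are in general not compact. We do not decide whether the compact quotients alone separate the elements of $\fk(E_{10})$.

\section{Preliminaries}

Our reference for Kac--Moody algebras is \cite{Kac}. Throughout, $k$ is a field of characteristic $0$ and $I=\sqrt{-1}$.

\subsection{Kac--Moody algebras}
Let $A\in\ZZ^{n\times n}$ be any generalized Cartan matrix. As in \cite{HKL}, the \textbf{Kac--Moody algebra} $\fg=\fg(A)$ over $k$ has generators $e_i,f_i,h_i$ and relations
\[[h_i,h_j]=0,\quad [h_i,e_j]=a_{ij}e_j,\quad [h_i,f_j]=-a_{ij}f_j,\quad [e_i,f_j]=\delta_{ij}h_i,\]
\[(\ad e_i)^{1-a_{ij}}e_j=0=(\ad f_i)^{1-a_{ij}}f_j\quad(i\ne j).\]
We have $\fg=\fn_-\oplus\fh\oplus\fn_+$, where the $h_i$ form a basis of $\fh$ and $\fn_+$ is presented by the Serre relations on the $e_i$. The components of $x\in\fg$ are written $x_-,x_0,x_+$, and $x_{\le0}:=x_-+x_0$. The algebra is graded by $Q=\bigoplus\ZZ\alpha_i$, and $Q$ is paired with $\fh$ by $\alpha_j(h_i)=a_{ij}$. Let $x\mapsto x^*$ be the linear anti-automorphism that swaps $e_i$ and $f_i$ and fixes $\fh$.

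A simple graph $D$ defines a simply laced matrix, and we write $\fg(D)$ for its algebra, with generators indexed by the vertices. For finite $D$ we use two standard facts \cite[Lem.~1.5, Thms.~2.2, 9.11, 11.7]{Kac}.
\begin{itemize}
\item[(K1)] No non-zero element of $\fn_+$ commutes with all $f_v$.
\item[(K2)] If $k=\RR$, $\gamma=\sum\gamma_v\alpha_v>0$ and $0\ne x\in\fg(D)_\gamma$, then $[x,x^*]$ is a positive multiple of $\sum\gamma_vh_v$.
\end{itemize}

\subsection{The maximal compact subalgebra}
The \textbf{maximal compact subalgebra} is $\fk=\fk(A)=\{x\in\fg\mid x^*=-x\}$. Put $X_i=e_i-f_i$ and $P_m(t)=\prod_{r=0}^m(t-(m-2r)I)\in\ZZ[t]$. Note that $P_d$ divides $P_m$ if $d\le m$ and $d\equiv m\pmod 2$.

\begin{theorem}[{\cite{Be}, \cite[\S2.4]{HKL}}]\label{berman}
The Lie algebra $\fk$ is presented by the generators $X_i$ and the relations $P_{|a_{ij}|}(\ad X_i)X_j=0$ for $i\ne j$. An element of $\fk$ all of whose components have height at most $r$ is a linear combination of brackets of at most $r$ generators.
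\end{theorem}

The proof in \cite{HKL} uses symmetrizability only to know that $\fn_+$ is presented by the Serre relations. With the above definition of $\fg$ it therefore applies to every $A$.

\subsection{Cover diagrams}

\begin{definition}
A \textbf{coloured diagram} for $A$ is a simple graph $D$ whose vertex set is a disjoint union of cocliques $D_1,\dots,D_n$, such that for $i\neq j$ the number $d_i(v)$ of neighbours in $D_i$ of a vertex $v\in D_j$ is at most $|a_{ij}|$. It is a \textbf{cover} if no $D_i$ is empty and always $d_i(v)=|a_{ij}|$. It is a \textbf{partial cover} if it is finite and always $d_i(v)\equiv a_{ij}\pmod2$.
\end{definition}

Finite covers, used in \cite{HKL}, exist only for symmetrizable $A$. Infinite ones always exist: start with one vertex of each colour and repeatedly attach to each vertex its missing neighbours as new leaves. (Infinite unfoldings also occur in the theory of cluster algebras \cite{HL}.) Fix such a locally finite forest $T$, and let $k=\RR$.

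Let $\hat\fg$ be the space of formal sums $\sum_vc_vh_v+\sum_{\gamma\ne0} x_\gamma$ with $x_\gamma\in\fg(T)_\gamma$, in which the heights of the $\gamma$ are bounded above and below. Roots have connected support and $T$ is locally finite. Hence each coefficient of a bracket is a finite sum, and $\hat\fg$ is a Lie algebra. The elements
\[E_i=\sum_{v\in T_i}e_v,\qquad F_i=\sum_{v\in T_i}f_v,\qquad H_i=\sum_{v\in T_i}h_v\]
satisfy the defining relations of $\fg$. For the Serre relations, note that the operators $\ad e_u$ with $u\in T_i$ commute, that all but $|a_{ij}|$ of them kill a given $e_v$ with $v\in T_j$, and that the squares of the others do. We obtain a homomorphism $\hat\varphi\colon\fg\to\hat\fg$. Its kernel is graded, is stable under $*$, and meets $\fh$ and each $\RR e_i$ trivially. We denote its image by $\bar\fg=\bar\fn_-\oplus\fh\oplus\bar\fn_+$.

\begin{lemma}\label{positive}
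If $0\ne x\in\bar\fn_+$, then $[x,x^*]_0=\sum c_ih_i$, where the $c_i$ are non-negative and not all zero.
\end{lemma}

\begin{proof}
Write $x=\sum x_\gamma$ in $\hat\fg$. Then $\sum c_iH_i=\sum_\gamma[x_\gamma,x_\gamma^*]$. Compare the coefficients of $h_v$ and use (K2).
\end{proof}

\subsection{The Gabber--Kac theorem in general}\label{secGK}

\begin{proposition}\label{vanishing}
Let $\beta\in Q$ satisfy $\beta(h_i)\le0$ for all $i$. Then the Lie algebra homology $H_q(\bar\fn_+)$ vanishes in degree $\beta$ for all $q\geq1$.
\end{proposition}

\begin{proof}
Write $\fn=\bar\fn_+$ and define $\chi\in\fh^*$ by $\chi(h_i)=1$. By Lemma~\ref{positive}, $\langle x,y\rangle:=\chi([x,y^*]_0)$ is an inner product on $\fn$. For $x\in\fn$ let $B(x)$ be the operator $z\mapsto[x^*,z]_+$ on $\fn$, let $N(x)$ be its adjoint, and write $x\cdot z=N(x)z$. We first establish three identities.

Since $\langle x\cdot z,y\rangle=\chi([[x^*,y],z^*]_0)$, the Jacobi identity gives
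\begin{equation}\label{torsion}
x\cdot z-z\cdot x=[x,z].
\end{equation}

Next put $R(x,y)=[B(y),N(x)]-N(B(y)x)-B(B(x)y)-\ad[y^*,x]_0$. The last two terms together send $z$ to $-[[y^*,x]_{\le0},z]_+$. Using \eqref{torsion} three times we get
\begin{equation}\label{bianchi}
R(x,y)z-R(z,y)x=\bigl([y^*,[x,z]]-[x,[y^*,z]]-[[y^*,x],z]\bigr)_+=0.
\end{equation}

For $u\in\bar\fg$ let $T_u$ be the operator $z\mapsto[u,z]_+$ on $\fn$. Then $K(u,v)=T_{[u,v]}-[T_u,T_v]$ has finite rank. The cyclic sum of $K([u,v],w)$ equals the cyclic sum of $[T_w,K(u,v)]$, so $c=\tr K$ is a $2$-cocycle. It has degree zero, and $c(e_i,f_i)=2$. Hence the cocycle $c'(u,v)=c(u,v)-2\chi([u,v]_0)$ vanishes whenever $u$ is one of the $e_i$ or $f_i$. The elements $u$ with $c'(u,\cdot)=0$ form a subalgebra, so $c'=0$. Evaluating at $(y,x^*)$ for $x,y\in\fn$ yields
\begin{equation}\label{ricci}
\tr\bigl(z\mapsto[y,[x^*,z]_{\le0}]_+\bigr)=2\langle x,y\rangle .
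\end{equation}

Now let $(x_a)$ be an orthonormal basis of $\fn$ with $x_a$ of degree $\beta_a$. Extend operators on $\fn$ to derivations of $\bigwedge\fn$. Let $\varepsilon(x)$ be exterior multiplication by $x$ and $\iota(x)$ its adjoint, and abbreviate $N(x_a)$ to $N_a$, and likewise for $B,\varepsilon,\iota$. All sums below are finite in each degree. By \eqref{torsion} the boundary operator is, up to sign, $\partial=\sum N_a\iota_a$, and its adjoint is $\partial^\dagger=\sum\varepsilon_bB_b$. We have
\[\iota_a\varepsilon_b=\delta_{ab}-\varepsilon_b\iota_a,\qquad N_a\varepsilon_b=\varepsilon_bN_a+\varepsilon(x_a\cdot x_b),\qquad \iota_aB_b=B_b\iota_a+\iota(x_b\cdot x_a),\]
\[\sum_aN_a\,\iota(x_b\cdot x_a)=\sum_aN(B_bx_a)\,\iota_a,\qquad \sum_b\varepsilon(x_a\cdot x_b)B_b=\sum_b\varepsilon_bB(B_ax_b).\]
Substituting these into $\Delta=\partial\partial^\dagger+\partial^\dagger\partial$ gives
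\[\Delta=\sum_aN_aB_a+\sum_{a,b}\varepsilon_bR(x_a,x_b)\iota_a+\sum_{a,b}\varepsilon_b\ad[x_b^*,x_a]_0\,\iota_a-\sum_{c,d}\varepsilon(x_c\cdot x_d)\,\iota(x_d\cdot x_c).\]
The second sum vanishes by \eqref{bianchi}. In degree $\beta$ the third sum is $\sum(\beta_a-\beta)([x_a,x_b^*]_0)\,\varepsilon_b\iota_a$, and
\[\beta_a([x_a,x_b^*]_0)=\tr\bigl(z\mapsto[x_b,[x_a^*,z]_0]\bigr).\]
The coefficient of $\varepsilon_b\iota_a$ in the fourth sum, including its sign, is
\[-\sum_{c,d}\langle x_d,[x_c^*,x_b]_+\rangle\langle x_c,[x_d^*,x_a]_+\rangle=\tr\bigl(z\mapsto[x_b,[x_a^*,z]_-]_+\bigr).\]
By \eqref{ricci} the two traces add up to $2\chi([x_a,x_b^*]_0)$. Thus, in degree $\beta$,
\[\Delta=\sum_aN_aB_a+\sum_{a,b}(2\chi-\beta)([x_a,x_b^*]_0)\,\varepsilon_b\iota_a .\]
The first sum is positive semidefinite. The second is the derivation attached to the form $(2\chi-\beta)([x,y^*]_0)$ on $\fn$, which is positive definite by Lemma~\ref{positive}. So $\Delta$ is invertible on the finite-dimensional space $(\bigwedge^q\fn)_\beta$ for $q\ge1$, and the homology vanishes.
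\end{proof}

\begin{theorem}\label{GK}
For every generalized Cartan matrix the map $\hat\varphi$ is injective. Over any field of characteristic $0$, the only graded ideal of $\fg$ that meets $\fh$ trivially is zero.
\end{theorem}

\begin{proof}
Otherwise choose $0\ne z\in\ker\hat\varphi$ of degree $\beta>0$ with the height of $\beta$ minimal; this height is at least $2$. Then $[f_i,z]=0$ for all $i$. As $\ad e_i$ is locally nilpotent, $\beta(h_i)\le0$ for all $i$. Write $z=\partial c$ with $c\in(\bigwedge^2\fn_+)_\beta$. By minimality, $(\bigwedge^q\fn_+)_\beta=(\bigwedge^q\bar\fn_+)_\beta$ for $q\ge2$. For $\bar\fn_+$ the chain $c$ is a cycle, hence a boundary by Proposition~\ref{vanishing}. So $c$ is a boundary for $\fn_+$ as well, and $z=0$, a contradiction.

Lemma~\ref{positive} now shows that $0\neq[x,x^*]\in\fh$ for every non-zero root vector $x$. This proves the second claim over $\RR$. That claim amounts to the injectivity of the maps $x\mapsto([f_i,x])_i$ on the positive root spaces, which are defined over $\QQ$, so it holds over $k$.
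\end{proof}

\section{Some algebraic properties of $\fk$}\label{secquot}

Recall the arrows and the matrix $A^\flat$ from the introduction. By Theorem~\ref{berman} there is an epimorphism $\fk(A)\to\fk(A^\flat)$, whose kernel is generated by the elements
\begin{equation}\label{kernel}
[X_j,[X_j,X_i]]+X_i,\qquad i\to j\text{ an arrow on an oriented cycle}.
\end{equation}
Such an element is non-zero if $a_{ji}\ne-1$, since then $[e_j,[e_j,e_i]]\neq0$. The new arrows of $A^\flat$ only join vertices that already lie on a common oriented cycle, so $(A^\flat)^\flat=A^\flat$. If $A$ is symmetrizable, then $\prod a_{ij}=\prod a_{ji}$ along every cycle, so $A^\flat=A$.

\subsection{Partial covers}

\begin{lemma}\label{phiD}
For a partial cover $D$, the assignment $X_i\mapsto\sum_{u\in D_i}X_u$ defines a homomorphism $\varphi_D\colon\fk(A)\to\fk(D)$.
\end{lemma}

\begin{proof}
Let $v\in D_j$. The operators $\ad X_u$ with $u\in D_i$ commute. The element $X_v$ is a sum of joint eigenvectors, with eigenvalue $\pm I$ for each of the $d_i(v)$ neighbours $u$ of $v$ and eigenvalue $0$ for the other $u$. So $P_{d_i(v)}(\ad\sum X_u)$ kills $X_v$, and $P_{d_i(v)}$ divides $P_{|a_{ij}|}$.
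\end{proof}

\begin{proposition}\label{complete}
If $A=A^\flat$, then every finite coloured diagram $S$ is an induced subdiagram of a partial cover.
\end{proposition}

\begin{proof}
Let $\nu_j$ be $n$ plus the number of indices from which $j$ can be reached along arrows, $j$ included. Then $n<\nu_j\le2n$, so all ratios $\nu_i/\nu_j$ are less than $2$. If $a_{ij}=a_{ji}=-1$, then $\nu_i=\nu_j$. If $i\to j$ and $a_{ji}\le-3$, then $\nu_i<\nu_j$, because this arrow lies on no oriented cycle.

Choose sets $D_i\supseteq S_i$ of size $2M\nu_i$ for a large integer $M$. The edges between $D_i$ and $D_j$ can be chosen independently for each pair $\{i,j\}$. So fix a pair with $p=|a_{ij}|$ and $q=|a_{ji}|$ non-zero.

Attach new leaves to the bipartite graph on $S_i\cup S_j$ until all vertices of $S_j$ have degree $p$ and all vertices of $S_i$ have degree $q$. Arrange copies of the result in an array with $p$ rows and $q$ columns. Identify the copies of each new leaf of colour $j$ along columns, and those of each new leaf of colour $i$ along rows. The graph obtained has degrees exactly $p$ and $q$ and contains $S_i\cup S_j$ as an induced subgraph. Take two copies of it, so that the numbers $b_i,b_j$ of vertices of the two colours are even.

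It remains to add $(2M\nu_i-b_i,\,2M\nu_j-b_j)$ vertices. We add disjoint stars. Up to exchanging $i$ and $j$, the degree conditions allow stars with the following numbers of vertices of colours $i$ and $j$:
\[\begin{array}{ll}
p,q\text{ odd:}&(1,1),\quad(1,3)\text{ if }q\ge3,\quad(3,1)\text{ if }p\ge3;\\
p\text{ even, }q\text{ odd:}&(0,1),\quad(2,1);\\
p,q\text{ even:}&(0,1),\quad(1,0).
\end{array}\]
If $p=q=1$, then $b_i=b_j$ and $\nu_i=\nu_j$, and we are done. In every other case $(\nu_i,\nu_j)$ lies in the interior of the cone spanned by the listed vectors. Each vector of that cone with even entries is a non-negative integral combination of them, so every large $M$ works.
\end{proof}

\begin{corollary}\label{separate}
Let $A=A^\flat$ and $k\subseteq\RR$. For $0\ne x\in\fk(A)$ there is a connected partial cover $D$ with $\varphi_D(x)\ne0$.
\end{corollary}

\begin{proof}
Let $r$ be the largest height occurring in $x$. Write $x$ as a Lie polynomial of degree $r$ in the $X_i$, with leading part $G$. Then $G(e_1,\dots,e_n)\ne0$ is the height $r$ part of $x$. By Theorem~\ref{GK}, $G(E_1,\dots,E_n)$ has a non-zero component in some $\fg(T)_\gamma$. Let $S\subseteq T$ be the support of $\gamma$, which is connected. Embed $S$ in a partial cover by Proposition~\ref{complete}, and let $D$ be the connected component containing it. The height $r$ part of $\varphi_D(x)$ is $G$ evaluated at the sums $\sum_{u\in D_i}e_u$. Its $\gamma$-component is computed inside $\fn_+(S)$, which is a retract of both $\fn_+(D)$ and $\fn_+(T)$. It is therefore non-zero.
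\end{proof}

\subsection{A trace inequality}

\begin{lemma}\label{trace}
Let $x,y$ be endomorphisms of a finite-dimensional complex vector space $V$. Suppose that $[x,[x,y]]=y$ and that $x$ is a sum of eigenvectors of $\ad y$ with odd integer eigenvalues. Then $\tr x^2$ and $\tr y^2$ are real and $\tr x^2\le\tr y^2$. If equality holds, then $[y,[y,x]]=x$.
\end{lemma}

\begin{proof}
Put $R=\exp(\pi Iy)$ and $S=\exp(\pi Ix)$, so that $RxR^{-1}=-x$ and $SyS^{-1}=-y$. The nilpotent part of $x$ commutes with $y$, because $y$ is a sum of eigenvectors of $\ad x$. It is therefore both fixed and negated by $R$. So $x$ is diagonalizable, and so is $y$ by the same argument. The operator $S^2$ commutes with $y$ and is inverted by $R$, so $S^4=1$. Also $R^2=RSR^{-1}S^{-1}=S^{-2}$.

We may thus assume that the eigenvalues of $x$ and $y$ all lie in $\ZZ$ or all lie in $\frac12+\ZZ$. Every $\mathfrak{sl}_2$-module satisfies the hypotheses, with $x=h/2$ and $y=(e+f)/2$. Tensoring with the two-dimensional one doubles $\tr y^2-\tr x^2$ and replaces $[y,[y,x]]-x$ by two copies of itself. So we may assume that all eigenvalues lie in $\frac12+\ZZ$.

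Let $V_c$ and $V'_c$ be the eigenspaces of $x$ and $y$. Then $yV_c\subseteq V_{c-1}+V_{c+1}$ and $RV_c=V_{-c}$. We claim that for every integer $r\ge1$
\[\bigoplus_{|c|>r}V_c\ \cap\ \bigoplus_{|c|<r}V'_c=0 .\]
The left side is $R$-stable, so if it is non-zero it contains an eigenvector $v$ of $R$. Since $R$ acts on the $V'_c$ by $I$ and $-I$ alternately, $v$ involves at most $r$ eigenvalues of $y$. Hence $\CC[y]v$ is spanned by $v,\dots,y^{r-1}v$ and lies in $\bigoplus_{|c|>1}V_c$. Its projections to $\bigoplus_{c>0}V_c$ and to $\bigoplus_{c<0}V_c$ are then stable under $y$, hence under $R$. But $R$ exchanges these two sums. So both projections vanish, which proves the claim.

Consequently $y$ has at most as many eigenvalues of absolute value less than $r$ as $x$ has. This gives $\tr x^2\le\tr y^2$. In case of equality the two spectra, being symmetric, coincide.

Assume equality, let $d$ be the largest eigenvalue, and take $0\ne v\in V_d$. The space $Z=\CC[y]v$ has dimension at most $2d+1$. Its subspace $Z_s=\langle v,\dots,y^sv\rangle$ lies in $\bigoplus_{c\ge d-s}V_c$. As $Rv\in Z\cap V_{-d}$, we have $Z\ne Z_{2d-1}$. Thus $\dim Z=2d+1$, and $\dim Z_s=s+1$ for $0\le s\le 2d$. By counting dimensions, $Z_s\cap RZ_{2d-s}$ is non-zero, and it lies in $V_{d-s}$. These $2d+1$ subspaces span $Z$. Hence $Z$ is $x$-stable, and $x|_Z$ is determined by the triple
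\[(Z,y,v)\cong\bigl(\CC[t]/(t-d)(t-d+1)\cdots(t+d),\ t,\ 1\bigr).\]
The same description applies to the irreducible $\mathfrak{sl}_2$-module of dimension $2d+1$, so $Z$ is isomorphic to that module.

Now apply this argument to the transposed pair and an eigenvector $\xi\in V^*$ of $x^{\mathsf T}$ with eigenvalue $d$ and $\xi(v)\ne0$. The annihilator of $\CC[y^{\mathsf T}]\xi$ is an invariant complement to $Z$, on which equality holds again. By induction $V$ is a sum of $\mathfrak{sl}_2$-modules, and $[y,[y,x]]=x$.
\end{proof}

\begin{corollary}\label{factor}
Every finite-dimensional representation of $\fk(A)$ factors through $\fk(A^\flat)$.
\end{corollary}

\begin{proof}
A representation $\rho$ is defined over a finitely generated field, so we may take $k=\CC$. For an arrow $i\to j$, Lemma~\ref{trace} applies to $x=I\rho(X_i)$ and $y=I\rho(X_j)$. Around an oriented cycle all the resulting inequalities must be equalities. Hence $\rho$ kills the elements \eqref{kernel}.
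\end{proof}

\begin{example}
For $A=\left(\begin{smallmatrix}2&-1&-1\\-3&2&-1\\-1&-1&2\end{smallmatrix}\right)$ the matrix $A^\flat$ is of affine type $A_2^{(1)}$, and $\fk(A)$ is not residually finite-dimensional.
\end{example}

\section{Higher spin representations}

\subsection{The twisted Fock space}
Let $D$ be a finite simple graph and let $k=\RR$. Let $\Lambda$ be the root lattice of $D$ modulo the radical of its standard form $(\cdot|\cdot)$, and put $\fa=\Lambda\otimes\RR$ and $\ell=\dim\fa$. We keep the notation $\alpha_v$ for the images of the simple roots, and write $s_v$ for the corresponding reflections.

Let $\hat\Lambda$ be the central extension of $\Lambda$ by $\{\pm1\}$ with commutator map $(-1)^{(\cdot|\cdot)}$, and write $a\mapsto\bar a$ for the projection. Let $\cC$ be the $2^\ell$-dimensional quotient of $\RR[\hat\Lambda]$ in which the central element equals $-1$ and $a^2=(-1)^{(\bar a|\bar a)/2}$ for all $a\in\hat\Lambda$. Choose lifts $\Gamma_v\in\hat\Lambda$ of the $\alpha_v$. In $\cC$ they square to $-1$, and two of them anticommute or commute according as the vertices are adjacent or not.

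Consider operators $\lambda(m)$, linear in $\lambda\in\fa$ and indexed by odd integers $m$, with
\[[\lambda(m),\mu(m')]=\tfrac m2(\lambda|\mu)\,\delta_{m+m',0}.\]
They act on the polynomial algebra $\cF$ in the $\lambda(-m)$ with $m>0$, where $\lambda(m)1=0$ for $m>0$. Giving $\lambda(-m)$ degree $m$, we have $\cF=\bigoplus_{N\geq0}\cF_N$ with every $\cF_N$ finite-dimensional. Put
\[\phi_\lambda=\sum_{m>0}\tfrac2m\lambda(-m)w^m,\qquad\psi_\lambda=-\sum_{m>0}\tfrac2m\lambda(m)w^{-m},\qquad E(\lambda,w)=e^{\phi_\lambda}e^{\psi_\lambda},\qquad U(\lambda)=\CT E(\lambda,w),\]
where $\CT$ denotes the constant term in $w$. The operator $U(\lambda)=U(-\lambda)$ preserves each $\cF_N$. The group $\Orth(\fa)$ acts on $\cF$, and $gU(\lambda)g^{-1}=U(g\lambda)$.

\begin{proposition}\label{rep}
The assignment $X_v\mapsto\frac12U(\alpha_v)\otimes\Gamma_v$ defines representations $\rho_N$ of $\fk(D)$ on the spaces $\cF_N\otimes\cC$. They are defined over $\QQ$.
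\end{proposition}

\begin{proof}
Moving the annihilation operators to the right gives
\[E(\lambda,z)E(\mu,w)=\Bigl(\frac{1-w/z}{1+w/z}\Bigr)^{(\lambda|\mu)}{:}E(\lambda,z)E(\mu,w){:}\,.\]
So $U(\lambda)$ and $U(\mu)$ commute if $(\lambda|\mu)=0$. If $(\lambda|\mu)=-1$, the scalar factors for the two orders add up to $2\sum_{r\in\ZZ}(w/z)^r$, whence
\[U(\lambda)U(\mu)+U(\mu)U(\lambda)=2U(\lambda+\mu).\]
For adjacent $u,v$ the bracket of the images of $X_u$ and $X_v$ is therefore $\frac12U(\alpha_u+\alpha_v)\otimes\Gamma_u\Gamma_v$. Since $(-\alpha_u|\alpha_u+\alpha_v)=-1$, a second bracket with the image of $X_u$ gives $-\frac12U(\alpha_v)\otimes\Gamma_v$. Now apply Theorem~\ref{berman}.
\end{proof}

\begin{example}
The representation $\rho_0$ is a generalized spin representation in the sense of \cite{HKL}. On $\cF_1=\fa$ we have $U(\lambda)\mu=\mu-2(\lambda|\mu)\lambda$. On $\cF_2=\Sym^2\fa$ we have $U(\lambda)=1-2\lambda\partial_\lambda+\lambda^2\partial_\lambda^2$, where $\partial_\lambda$ is the derivation with $\partial_\lambda\mu=(\lambda|\mu)$. Up to normalization these are the formulas for spin $\frac32$ and $\frac52$ in \cite{KN} and \cite[(45), (46)]{KNV}.
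\end{example}

Put $\rho=\bigoplus\rho_N$. We use the following facts about the lattice vertex algebra $V_\Lambda$, which contains $\fa$ and elements $e^a$ for $a\in\hat\Lambda$. They hold for every non-degenerate even lattice, and we complexify where necessary.
\begin{itemize}
\item[(V1)] $V_\Lambda$ is simple \cite{Do}. The zero modes of $e^{\Gamma_v}$, $e^{\Gamma_v^{-1}}$ and $\alpha_v$ are the images of $e_v,f_v,h_v$ under a representation $\tau$ of $\fg(D)$ on $V_\Lambda$ \cite{Fr}, \cite{Bo}. On the span of $\fa$ and $e^{\Gamma_v^{\pm1}}$ these three operators give the adjoint action of $\mathfrak{sl}_2$ on $\mathfrak{sl}_2\oplus\alpha_v^\perp$.
\item[(V2)] Let $\theta$ be the involution of $V_\Lambda$ with $\theta\lambda=-\lambda$ and $\theta e^a=(-1)^{(\bar a|\bar a)/2}e^{a^{-1}}$. Then $\cF\otimes\cC$ is a $\theta$-twisted $V_\Lambda$-module with
\[Y(\lambda,z)=\sum_m\lambda(m)z^{-m/2-1},\qquad Y(e^a,z)=2^{-(\bar a|\bar a)}z^{-(\bar a|\bar a)/2}E(\bar a,z^{1/2})\otimes a\]
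(\cite[Thm.~9.5.3]{FLM}; see also \cite{BK}). In particular, if $u$ is fixed by $\theta$, then the commutator of the residue of $Y(u,z)$ with $Y(u',z)$ is $Y(u_0u',z)$.
\end{itemize}
The vector $e^{\Gamma_v}-e^{\Gamma_v^{-1}}$ is fixed by $\theta$, and the residue of its field is $\rho(X_v)$. Since the $X_v$ generate $\fk(D)$,
\begin{equation}\label{comm}
[\rho(x),Y(u,z)]=Y(\tau(x)u,z)\qquad\text{for all }x\in\fk(D),\ u\in V_\Lambda.
\end{equation}
By (V1), $\exp(\frac\pi2\tau(X_v))$ acts on $\fa$ as $s_v$. So conjugation by $\exp(\frac\pi2\rho(X_v))$ sends $\lambda(m)$ to $(s_v\lambda)(m)$. Evaluating on $\cF_0\otimes\cC$ we find
\begin{equation}\label{weyl}
\exp\bigl(\tfrac\pi2\rho(X_v)\bigr)=s_v\otimes\exp\bigl(\tfrac\pi4\Gamma_v\bigr).
\end{equation}
In particular $\exp(2\pi\rho(X_v))=-1$, so all the $\rho_N$ are spinorial.

\subsection{The simply laced case}

\begin{theorem}\label{faithful}
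If $D$ is connected and not of affine type, then $\bigcap_N\ker\rho_N=0$.
\end{theorem}

\begin{proof}
By the twisted Jacobi identity, the vectors $u$ with $Y(u,z)=0$ form an ideal of $V_\Lambda$. It does not contain the vacuum, so it is zero. Hence $\ker\rho\subseteq\ker\tau$ by \eqref{comm}. As $\fk(D)\cap\fh=0$, it suffices to show that $\ker\tau\subseteq\fh$.

Since $D$ is not affine, some $h\in\fh$ has $\alpha_v(h)>0$ for all $v$ \cite[Thm.~4.3]{Kac}. The ideal $\ker\tau$ is $\ad h$-stable, so it is the sum of its intersections with $\fn_-$, $\fh$ and $\fn_+$. Suppose it meets $\fn_+$, and choose in the intersection an eigenvector $x$ of $\ad h$ with the smallest eigenvalue. Then $[f_v,x]$ lies in $\ker\tau\cap\RR h_v=0$ for every $v$, contrary to (K1). The same argument applies to $\fn_-$.
\end{proof}

\begin{proposition}\label{reductive}
Let the vertex set of $D$ be a disjoint union of cocliques $D_1,\dots,D_n$. Let $\fl$ be the Lie algebra generated by the operators $Y_i=\sum_{v\in D_i}\rho_N(X_v)$. Let $H\le\Orth(\fa)$ be the Zariski closure of the group $W$ generated by the involutions $\sigma_i=\prod_{v\in D_i}s_v$. Then the identity component $H^\circ$, acting on the factor $\cF_N$, normalizes $\fl$. Moreover, $\fl$ is reductive.
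\end{proposition}

\begin{proof}
We have $\fl\subseteq\End(\cF_N)\otimes\cC$. By \eqref{weyl} the elements $\exp(\frac\pi2Y_i)=\sigma_i\otimes g_i$ normalize $\fl$, where $g_i$ is a product of elements $\exp(\frac\pi4\Gamma_v)$. Conjugation by such an element permutes the finite image of $\hat\Lambda$ in $\cC$. So a subgroup of finite index in $W$, acting on $\cF_N$ alone, normalizes $\fl$. Hence so does $H^\circ$.

The $(-1)$-eigenspace $\fa_i$ of $\sigma_i$ is spanned by the orthogonal roots $\alpha_v$, $v\in D_i$, so it is positive definite. If $u$ lies in a totally isotropic $W$-submodule of $\fa$, then $u-\sigma_iu\in\fa_i$ is isotropic and hence zero. Thus $u$ is orthogonal to every $\fa_i$, and $u=0$. It follows that every submodule of $\fa$ is non-degenerate. So $\fa$ is completely reducible and $H$ is reductive.

By Mostow's theorem \cite{Mo}, nested reductive real algebraic groups are simultaneously self-adjoint for a suitable inner product. Apply this to $H\le\Orth(\fa)$. After rescaling, the inner product has the form $(J\,\cdot|\cdot)$ with an involution $J\in\Orth(\fa)$. Give $\cF$ the inner product for which the adjoint of $\lambda(m)$ is $(J\lambda)(-m)$, and give $\cC$ the one for which $\hat\Lambda$ acts orthogonally. Writing $\dagger$ for adjoints, we have $U(\lambda)^\dagger=U(J\lambda)$ and $\Gamma_v^\dagger=-\Gamma_v$.

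Fix $i$ and put $p=(\sigma_i^\dagger\sigma_i)^{1/4}$. Real powers of a positive element of an algebraic group stay in that group, so $p\in H^\circ$. Because $\sigma_i^2=1$, the element $p\sigma_ip^{-1}$ is the orthogonal factor in the polar decomposition of $\sigma_i$. It therefore commutes with $J$. Its eigenspace $p\fa_i$ is $J$-stable and positive definite for $(\cdot|\cdot)$, so $J$ fixes it pointwise. Hence
\[pY_ip^{-1}=\tfrac12\sum_{v\in D_i}U(p\alpha_v)\otimes\Gamma_v\]
is skew-adjoint, and $Y_i^\dagger=-p^2Y_ip^{-2}\in\fl$. Thus $\fl$ is closed under taking adjoints, and so it is reductive.
\end{proof}

\subsection{Arbitrary Kac--Moody algebras}

\begin{theorem}\label{main}
Let $A$ be a generalized Cartan matrix and $k$ a field of characteristic $0$. The following ideals of $\fk=\fk(A)$ coincide:
\begin{enumerate}
\item the intersection of the kernels of all finite-dimensional representations;
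\item the intersection of all ideals with finite-dimensional reductive quotient;
\item the kernel of $\fk(A)\to\fk(A^\flat)$.
\end{enumerate}
Thus $\fk$ is residually finite-dimensional if and only if $A=A^\flat$. In that case, and in particular if $A$ is symmetrizable, $\fk$ is a subdirect product of finite-dimensional reductive Lie algebras. These are semisimple if for every $i$ some $a_{ji}$ is odd.

Finally, for every $A$ the real Lie algebra $\fk$ has a finite-dimensional compact quotient in which no $X_i$ vanishes.
\end{theorem}

\begin{proof}
Corollary~\ref{factor} shows that (c) is contained in (a), and clearly (a) is contained in (b). It remains to prove that (b) is zero when $A=A^\flat$. Extension of scalars preserves reductivity and commutes with intersections of subspaces, so we may take $k=\QQ$. Let $0\ne x\in\fk$, and use Corollary~\ref{separate} to choose a connected partial cover $D$ with $\varphi_D(x)\ne0$.

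If $D$ is not affine, then $\rho_N(\varphi_D(x))\ne0$ for some $N$ by Theorem~\ref{faithful}. The image of $\rho_N\circ\varphi_D$ is reductive by Proposition~\ref{reductive}.

If $D$ is affine, then $\fk(D)$ embeds in a loop algebra $\mathring\fg[t,t^{-1}]$ with $\mathring\fg$ finite-dimensional and simple \cite[\S7.4]{Kac}. Evaluation at a point of the unit circle sends every $X_v$ into the compact real form of $\mathring\fg_\CC$. The circle has infinitely many points in $\QQ(I)$, and at one of them $\varphi_D(x)$ does not vanish. The corresponding image of $\fk$ is finite-dimensional over $\QQ$. It becomes compact over $\RR$, so it is reductive.

If $a_{ji}$ is odd, then $P_{|a_{ji}|}(0)\neq0$, and so $X_i\in[\fk,\fk]$. Under the stated hypothesis $\fk$ is therefore perfect, and its reductive quotients are semisimple.

For the last claim, observe that $(2,2)$ is a sum of vectors from each row of the list in the proof of Proposition~\ref{complete}. So every $A$ has a partial cover $D$ with two vertices of each colour. Choose the lifts $\Gamma_v$ so that the two of the same colour do not add up to zero in $\cC$. Then $\rho_0\circ\varphi_D$ sends each $X_i$ to a non-zero skew-adjoint operator.
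\end{proof}

\begin{remark}\label{shortcut}
For symmetrizable $A$ one can replace Corollary~\ref{separate} by the embedding $\fk\hookrightarrow\fk(D)$ attached to a finite cover in \cite[\S2.4]{HKL}. This case of the theorem then rests on the present section alone.
\end{remark}

\appendix
\section{Cartan--Bott periodicity for higher spin}

Horn and K\"ohl determined the image of $\rho_0$ for the $E_n$ series in the appendix of \cite{HKL}. Irreducibility for spin $\frac32$ and complete reducibility for spin $\frac52$ are proved in \cite{LK2} for invertible Cartan matrices. Non-compact images, among them $\so(288,32)$, are discussed in \cite[\S4]{KNV}. Here we decompose all the $\rho_N$ and compute their images.

Let $D$ be connected and of indefinite type, and let $(p,q)$ be the signature of $\fa$. Then $p\ge2$ and $q\ge1$, so $\ell\ge3$. The conformal vector of $V_\Lambda$ gives an action of the Virasoro algebra on $\cF$ with central charge $\ell$. For dual bases $(b_r)$, $(b^r)$ of $\fa$ it is
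\[L_j=\tfrac12\sum_{r,m}{:}b_r(m)b^r(2j-m){:}+\delta_{j,0}\tfrac{\ell}{16}.\]
The operators $\tau(X_v)$ kill the conformal vector, so by \eqref{comm} the $L_j$ commute with $U(\alpha_v)$. They commute with $\Orth(\fa_\CC)$ too, and hence with $U(\lambda)$ for all $\lambda\in\fa_\CC$ of norm $(\lambda|\lambda)=2$. Put
\[\cP_N=\{u\in\cF_N\mid L_ju=0\text{ for all }j>0\}.\]

The space $\cF$ carries a symmetric bilinear form with $(1|1)=1$ for which $\lambda(m)$ is the transpose of $\lambda(-m)$. The $U(\lambda)$ are symmetric for it. Combining transposition with the anti-involution $a\mapsto a^{-1}$ of $\cC$ gives an anti-involution of $\End(\cP_N)\otimes\cC$. Let $\fu_N$ be the Lie algebra of its skew elements.

\begin{thmA}
The form on $\cP_N$ is non-degenerate, and its signature $(p_N,q_N)$ is given by
\[\sum_{N\ge0}(p_N\pm q_N)t^N=\prod_{m\ge1}\frac{1-t^{2m}}{(1-t^{2m-1})^p(1\mp t^{2m-1})^q}.\]
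The module $\cF\otimes\cC$ is a direct sum of copies of the $\cP_N\otimes\cC$, and $\bigoplus_N\cP_N\otimes\cC$ is faithful. For each irreducible complex $\cC$-module $S$, the $\fk(D)$-module $\cP_N\otimes S$ is irreducible. For $N\ge1$, the image of $\fk(D)$ in $\End(\cP_N)\otimes\cC$ is $[\fu_N,\fu_N]$.
\end{thmA}

\begin{thmB}
Let $D=E_n$ with $n\ge10$, so that $(p,q)=(n-1,1)$. For every $N\ge0$, the image of $\fk(E_n)$ acting on $\cP_N\otimes\cC$ is
\[\begin{array}{lll}
\so(dp_N,dq_N),&d=2^{n/2},&\text{if }n\equiv0,2\pmod8,\\
\so(dp_N,dq_N)\oplus\so(dp_N,dq_N),&d=2^{(n-1)/2},&\text{if }n\equiv1\pmod8,\\
\mathfrak{su}(dp_N,dq_N),&d=2^{(n-1)/2},&\text{if }n\equiv3,7\pmod8,\\
\mathfrak{sp}(dp_N,dq_N),&d=2^{(n-2)/2},&\text{if }n\equiv4,6\pmod8,\\
\mathfrak{sp}(dp_N,dq_N)\oplus\mathfrak{sp}(dp_N,dq_N),&d=2^{(n-3)/2},&\text{if }n\equiv5\pmod8.
\end{array}\]
In particular, $\fk(E_{10})$ is a subdirect product of
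\[\so(32),\quad\so(288,32),\quad\so(1440,288),\quad\so(5568,1472),\quad\so(18432,5856),\quad\dots\]
\end{thmB}

\subsection{Virasoro primaries}
Choose an involution $J\in\Orth(\fa)$ for which $(J\,\cdot|\cdot)$ is positive definite. The induced inner product makes $\cF$ a unitary Virasoro module, with $L_0=\frac N2+\frac\ell{16}$ on $\cF_N$. Verma modules with central charge greater than $1$ and positive lowest weight are irreducible \cite[Lecture~8]{KR}. Hence
\begin{equation}\label{verma}
\cF=\bigoplus_{N,\mu}L_{-\mu}\cP_N,
\end{equation}
where $\mu$ runs over all partitions and $L_{-\mu}=L_{-\mu_1}L_{-\mu_2}\cdots$ is injective on $\cP_N$.

We now complexify. Write $\fa=\CC\kappa\oplus\CC\bar\kappa\oplus\fa'$, where $\kappa,\bar\kappa$ are isotropic, $(\kappa|\bar\kappa)=1$, and $\fa'$ is their orthogonal complement. Put $x_m=\kappa(-m)$ and $y_m=\bar\kappa(-m)$. The \emph{weight} of a monomial is its degree in the $x_m$ minus its degree in the $y_m$. This grading comes from a torus in $\SO(\fa)$. The next proof uses light-cone operators in the style of \cite{DDF}.

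\begin{lemma}\label{irreducible}
The operators $U(\lambda)$ with $(\lambda|\lambda)=2$ act irreducibly on $\cP_N$.
\end{lemma}

\begin{proof}
Let $M\neq0$ be an invariant subspace. By \eqref{weyl} and equivariance, the reflection in $\lambda$ acts as $\exp(\frac{\pi I}4(U(\lambda)-1))$. So $M$ is $\Orth(\fa)$-stable. Let $0\neq u\in M$ have the largest weight $b$; then $b\ge0$.

For $\epsilon\in\fa'$ of norm $2$, let $T_a$ be the coefficient of $t^a$ in $U(t\kappa+\epsilon)$, where $a\ge1$. Let $T'_a$ be the coefficient of $st^a$ in $U(t\kappa+s\bar\kappa+\sqrt{1-st}\,\epsilon)$, where $a\ge2$. These operators preserve $M$ and commute with the $L_j$. They raise the weight by $a$ and $a-1$ respectively, so they kill $u$.

The operators $T_a$, $T'_a$ and $L_j$ have order at most one in $\partial/\partial x_1$. They extend to $\cF[x_1^{-1}]$ with the same commutation relations. Let $R=\CC[x_1^{\pm1},x_3,x_5,\dots]$, and let $R'$ be the polynomial ring over $R$ in the variables coming from $\fa'$. Modulo operators that do not raise the $y$-degree, $L_{-j}$ for $j>0$ is multiplication by $x_1y_{2j-1}+\dots+x_{2j-1}y_1$. These elements form an $R$-basis of the linear forms in the $y_m$. Hence $\cF[x_1^{-1}]=\bigoplus_\mu L_{-\mu}R'$, and we can write $u=\sum L_{-\mu}f_\mu$ with unique $f_\mu\in R'$ of weight $b$.

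For $f\in R'$ we have
\[T_af=\tfrac1{a!}\CT\phi_\kappa^a\,e^{\phi_\epsilon}e^{\psi_\epsilon}f\in R'.\]
By uniqueness, $T_af_\mu=0$ for all $a\ge1$. Now $\phi_\kappa^ae^{\phi_\epsilon}$ is a power series with leading term $(2x_1w)^a$. So $e^{\psi_\epsilon}f_\mu$, a polynomial in $w^{-1}$, cannot have degree $a\ge1$. Thus $e^{\psi_\epsilon}f_\mu=f_\mu$, which forces $\psi_\epsilon f_\mu=0$. As the vectors $\epsilon$ span $\fa'$, we get $f_\mu\in R$.

For $f\in R$, the terms of $T'_af$ that involve only creation operators have no constant term. Therefore
\[T'_af=\tfrac1{a!}\CT\phi_\kappa^a\,e^{\phi_\epsilon}\psi_{\bar\kappa}f\in R'.\]
The same reasoning shows that $\psi_{\bar\kappa}f_\mu$ has degree at most one in $w^{-1}$. So $f_\mu$ depends only on $x_1$, and $f_\mu\in\CC x_1^b\subseteq\cP_b$. Since $u\in\cP_N$, equation \eqref{verma} gives $u\in\CC x_1^N$.

Thus every non-zero invariant subspace contains $x_1^N$, and by symmetry also $y_1^N$. These two vectors pair non-trivially, so the invariant subspace $M^\perp\subseteq\cP_N$ is zero.
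\end{proof}

\subsection{The resulting quotients}

\begin{proof}[Proof of Theorem A]
The involution $J$ preserves $\cP_N$, so the form is non-degenerate there and $p_N-q_N$ is the trace of $J$. The generating functions, the decomposition and faithfulness now follow from \eqref{verma} and Theorem~\ref{faithful}.

Let $\fl$ be the complexified image of $\fk(D)$ in $\End(\cP_N)\otimes\cC$. By a theorem of Benoist and de la Harpe \cite{BH}, an irreducible Coxeter group that is neither finite nor affine is Zariski dense in the orthogonal group of its Tits form modulo the radical. Proposition~\ref{reductive}, applied to cocliques of size one, shows that $\SO(\fa)$ normalizes $\fl$. Hence
\[U(\lambda)\otimes\Gamma_v\in\fl\qquad\text{for all $v$ and all $\lambda$ of norm }2.\]
By \eqref{weyl}, the associative algebra generated by $\fl$ contains $1\otimes\Gamma_v=\exp(\pi\rho(X_v))$. By Lemma~\ref{irreducible} it is all of $\End(\cP_N)\otimes\cC$. This proves irreducibility.

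Let $N\ge1$, and let $\mathfrak s$ be the Lie algebra generated by the $U(\lambda)$ of norm $2$ on $\cP_N$. The weights of $\cP_N$ lie between $-N$ and $N$, and the extreme weight spaces are spanned by $y_1^N$ and $x_1^N$. The element $T_{2N}\in\mathfrak s$ raises weights by $2N$ and sends $y_1^N$ to $\frac{(-2)^N}{N!}x_1^N$, so it has rank one. By Cartan's classification \cite{GQS}, an irreducible complex linear Lie algebra containing an element of rank one has derived algebra $\mathfrak{sl}$ or $\mathfrak{sp}$. In the second case $\SO(\fa)$ would preserve the symplectic form. This is impossible, because the module of harmonic tensors generated by $x_1^N$ is orthogonal and occurs exactly once in $\cP_N$. So $\mathfrak s\supseteq\mathfrak{sl}(\cP_N)$.

Let $\Sigma$, $\Sigma_0$ and $\Omega$ be the spaces of symmetric, traceless symmetric and skew operators on $\cP_N$. Brackets of odd length in the $U(\lambda)$ are symmetric, and those of even length are skew. It follows that $\fl$ contains $\Sigma_0\otimes\Gamma_v$ for all $v$. Since $\dim\cP_N\ge3$, commutators and anticommutators span
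\[[\Sigma_0,\Sigma_0]=\Omega,\qquad[\Sigma_0,\Omega]=\Sigma_0,\qquad\{\Sigma_0,\Omega\}=\Omega,\qquad\{\Sigma_0,\Sigma_0\}=\Sigma .\]
The algebra $\fu_N$ is spanned by the spaces $\Sigma\otimes a$ with $a^2=-1$ and $\Omega\otimes a$ with $a^2=1$, where $a$ runs over the products of the $\Gamma_v$. Bracketing with $\Sigma_0\otimes\Gamma_v$ and using induction on the length of $a$, we find that $\fl$ contains every $\Omega\otimes a$ and $\Sigma_0\otimes a$ that lies in $\fu_N$.

Suppose that $a^2=-1$ and that $a$ anticommutes with some $\Gamma_v$. Then $(\Gamma_va)^2=-1$, and
\[\Sigma\otimes a=[\Sigma_0\otimes\Gamma_v,\ \Sigma_0\otimes\Gamma_va]\subseteq\fl .\]
So the complexification of $\fu_N$ is the sum of $\fl$ and its centre. As $\fl$ is perfect, it is the derived algebra.
\end{proof}

\begin{proof}[Proof of Theorem B]
The case $N=0$ is the theorem of Horn and K\"ohl. For $n\ge10$ the Cartan matrix is invertible, so $\dim\cC=2^n$. Consider the Clifford algebra of Euclidean $n$-space, with orthonormal generators $v_1,\dots,v_n$. Its elements $v_1v_2v_3$ and $v_jv_{j+1}$ generate it and satisfy the relations of the $\Gamma_v$ \cite[Appendix]{HKL}. Hence it is isomorphic to $\cC$. It consists of one or two copies of the $d\times d$ matrices over $\RR$, $\CC$ or $\mathbb H$, with $d$ as listed. The anti-involution $a\mapsto a^{-1}$ is positive, so it is conjugate transposition in a suitable basis. Thus $\fu_N$ consists of one or two copies of the isometry algebra of a Hermitian form of signature $(dp_N,dq_N)$, and Theorem~A applies. For $n=10$ we have $d=32$, and the first values of $(p_N,q_N)$ are $(1,0)$, $(9,1)$, $(45,9)$, $(174,46)$ and $(576,183)$.
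\end{proof}

\end{document}
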